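\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Alexandrov's edge theorem]{Alexandrov's edge theorem for Hessian equations in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a $2$-convex function with $\sigma_2(D^2u)$ bounded above can fail to be differentiable only along hyperplane sections which run to the boundary of the domain. On each of them the function is affine and the jump of its gradient is constant. This extends Alexandrov's theorem for the planar Monge-Amp\`ere equation to all dimensions, with no convexity assumption and no positive lower bound for the right hand side. It is a special case of a theorem on corners of codimension $k-1$ for the $\sigma_k$-Hessian equation.
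\end{abstract}
\maketitle

\section{Introduction}

Alexandrov \cite{A} proved in 1942 that a convex surface of bounded Gauss curvature can lose differentiability only along straight edges, and that such an edge has no endpoint inside the surface. For a convex function of two variables with $\det D^2u\le\Lambda$, this says that $u$ is $C^1$ unless it is affine on a segment crossing the domain. No lower bound for the determinant is required, which makes the theorem useful in degenerate problems such as optimal transport \cite{FL}. It is natural to ask whether the theorem holds in $\R^n$ for the operator $\sigma_2$, whose admissible functions are no longer convex. We show that it does.

Let $\sigma_k(H)$ be the $k$-th elementary symmetric function of the eigenvalues of a symmetric matrix $H$, and let $\Gamma_k=\{\sigma_1\ge0,\dots,\sigma_k\ge0\}$. A continuous function $u$ is {\it $k$-convex} if $D^2u\in\Gamma_k$ in the viscosity sense. In that case $\sigma_k(D^2u)$ is defined as a measure \cite{TW1}, and we write $\sigma_k(D^2u)\le\Lambda$ if this measure is at most $\Lambda\,dx$.

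\begin{theorem}\label{thm1}
Let $u$ be $2$-convex in a domain $\Omega\subset\R^n$, $n\ge2$, with $\sigma_2(D^2u)\le\Lambda$. If $u$ is not differentiable at $x_0$, then there are vectors $p_-\neq p_+$ with the following property. Let $\Pi$ be the hyperplane through $x_0$ orthogonal to $p_+-p_-$. Then $u$ is affine on the component of $\Pi\cap\Omega$ containing $x_0$, and at every point $x$ of this component
\[
u(x+y)=u(x)+\max\{p_-\cdot y,\ p_+\cdot y\}+o(|y|).
\]
If $u$ has no such edge, then $u\in C^1(\Omega)$.
\end{theorem}

This result belongs to the interior regularity theory of the Hessian equation
\begin{equation}\label{eq}
\sigma_k(D^2u)=f,\qquad 2\le k\le n,
\end{equation}
whose Dirichlet problem was solved by Caffarelli-Nirenberg-Spruck \cite{CNS}. Interior gradient estimates are due to Trudinger \cite{T} and Chou-Wang \cite{CW}; for rough data see He \cite{He} and Liu-Ma-Zang \cite{LMZ}. For $k=2$ and smooth positive $f$, the interior $C^2$ estimate was proved by Heinz \cite{H} for $n=2$, by Warren-Yuan \cite{WY} and Qiu \cite{Q} for $n=3$, and by Guan-Qiu \cite{GQ} for convex solutions. Shankar-Yuan \cite{SY} settled $n=4$ with $f=1$, and Li-Wu \cite{LW} recently settled all dimensions. If $f$ is only between two positive constants, Lyu \cite{L} and He \cite{He} obtained $C^{1,\alpha}$ estimates. These results beyond the gradient bound all use the positivity of $f$. To our knowledge, the conclusion of Theorem \ref{thm1} was not known for $n\ge3$ even when $f\equiv0$.

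For $k\ge3$ there are singular solutions with smooth positive $f$ \cite{U}, and solutions may have corners \cite{C}. We determine the corners of highest codimension. Denote by $K_u(x)$ the Clarke subdifferential of a Lipschitz function $u$, that is, the compact convex set with support function
\[
h^u_x(y)=\lim_{r\to0}\ \esssup_{B_r(x)}\,Du\cdot y .
\]
As a preliminary step, we check in section 3 that a $k$-convex function with $\sigma_k(D^2u)\le\Lambda$ is locally Lipschitz, that $h^u_x$ is its tangent cone at $x$, and that $\dim K_u(x)\le k-1$.

\begin{theorem}\label{thm2}
Let $2\le k\le n$, and let $u$ be $k$-convex in $\Omega\subset\R^n$ with $\sigma_k(D^2u)\le\Lambda$. Suppose $\dim K_u(x_0)=k-1$, and let $\Pi$ be the $(n-k+1)$-plane through $x_0$ orthogonal to the affine hull of $K_u(x_0)$. Then on the component of $\Pi\cap\Omega$ containing $x_0$, the function $u$ is affine and $K_u(x)=K_u(x_0)$.
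\end{theorem}

Since edges reach the boundary, they can be excluded by boundary data.

\begin{theorem}\label{thm3}
Let $\Omega$ be a bounded domain, and let $u\in C(\bar\Omega)$ be $2$-convex with $\sigma_2(D^2u)\le\Lambda$. Then $u\in C^1(\Omega)$ in each of the following cases:
\begin{enumerate}
\item[(i)] $u=0$ on $\partial\Omega$;
\item[(ii)] $\Omega$ is convex, and there is no hyperplane $\Pi$ meeting $\Omega$ such that $u$ agrees with an affine function on $\Pi\cap\partial\Omega$.
\end{enumerate}
In case {\rm(i)} with $\Omega=B_1$, the gradient has a modulus of continuity in $B_{1/2}$ depending only on $n$ and $\Lambda$.
\end{theorem}

Simple examples show the limits of these statements. Every convex function of $k-1$ variables solves \eqref{eq} with $f=0$. So the edges do occur, $C^1$ cannot be improved to $C^{1,\alpha}$ in Theorem \ref{thm1}, and for $k\ge3$ corners of lower codimension can be curved. The bound on $f$ in Theorem \ref{thm1} cannot be relaxed to $f\in L^p$ for any $p<\infty$. Indeed, the convex function $u=(x_1^2+x_2^{2N})^{1/2}$ has $f=N(N-1)x_2^{4N-2}u^{-4}$, which is in $L^p_{loc}$ for integers $N\ge2p$, while $u$ fails to be differentiable exactly on $\{x_1=x_2=0\}$.

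\medskip

The classical proof in the plane estimates the area of the gradient image, and this is not available for non-convex functions. We measure a corner by a mean width $W$ of $K_u(x)$, and prove an additive doubling inequality for $W$. It forces the corners to fill out a submanifold of dimension $n-k+1$. This submanifold turns out to be minimal, and an integral estimate on it shows that it is flat. Doubling by the maximum principle was used for second derivatives in \cite{Q,SY}, with test functions of the type in \cite{GQ}. Our test function contains no derivative of $u$. It is treated by the reflection argument for multi-point functions of Ishii-Lions \cite{IL} and Brendle \cite{B}, together with averages of variable radius as in Demailly \cite{D}.

Section 2 contains the algebraic facts we need, and section 3 the facts on tangent cones. The doubling inequality is proved in section 4, and the three theorems in section 5.

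\section{Preliminaries}

Throughout the paper $m=k-1$. We write $A:H=\tr(AH)$ and $(a\otimes b)\xi=(b\cdot\xi)a$, and $a\odot b$ is the symmetric part of $a\otimes b$. The orthogonal projection onto a subspace $L$ is $P_L$, and $\tr_LH=P_L:H$. For a unit vector $e$, let $R_e=I-2e\otimes e$.

We use some standard facts from \cite{CNS}. The cone $\Gamma_k$ is convex, and $\sigma_k^{1/k}$ is concave and increasing on it. If $H\in\Gamma_k$, then $|H|\le\tr H$, and the restriction of $H$ to any hyperplane is in $\Gamma_{k-1}$. For $Y$ in the interior of $\Gamma_k$ set
\[
A(Y)=\frac{1}{(n-k+1)\sigma_{k-1}(Y)}\Big(\frac{\partial\sigma_k}{\partial Y_{ij}}(Y)\Big).
\]
This matrix is positive definite, commutes with $Y$ and has trace one. For $H\in\Gamma_k$, concavity gives
\begin{equation}\label{garding}
A(Y):H\ge0,\qquad\text{and}\qquad A(Y):Y\le A(Y):H\ \text{ if }\ \sigma_k(Y)\le\sigma_k(H).
\end{equation}

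The first lemma is known from the gradient estimates in \cite{CW}.

\begin{lemma}\label{neg}
If $|e|=1$ and $Y(e,e)\le0$, then $A(Y)(e,e)\ge\frac1n$.
\end{lemma}

\begin{proof}
Let $Y'$ be the restriction of $Y$ to $e^\perp$. By the concavity of $\sigma_{k-1}^{1/(k-1)}$,
\[
\sigma_{k-1}(Y)\le\sigma_{k-1}\Big(\frac{Y+R_eYR_e}2\Big)=\sigma_{k-1}(Y')+Y(e,e)\sigma_{k-2}(Y')\le\sigma_{k-1}(Y').
\]
The last term is the derivative of $\sigma_k$ at $Y$ in the direction $e\otimes e$.
\end{proof}

\begin{lemma}\label{block}
Let $H\in\Gamma_k$, $\dim L=n-m$ and $\tau=\tr_LH$. Then $\tau\ge0$ and
\begin{equation}\label{block1}
|HP_L|^2\le C(n)\,\tau\tr H.
\end{equation}
If $e$ is a unit vector with $\operatorname{dist}(e,L)\ge c>0$, then for some $C=C(c)$ we have $H(e,e)+C\tau\ge0$ and
\begin{equation}\label{block2}
|P_LHe|^2\le C\tau\,\big(H(e,e)+C\tau\big).
\end{equation}
\end{lemma}

\begin{proof}
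The restriction of $H$ to $L$ is in $\Gamma_1$, so $\tau\ge0$. By continuity we may assume $\tau>0$. For a unit vector $\nu\perp L$, the restriction of $H$ to $L+\R\nu$ is in $\Gamma_2$. This gives
\[
X^2:=|P_LHP_L|^2+2|P_LH\nu|^2\le\tau\big(\tau+2H(\nu,\nu)\big).
\]
Summing over an orthonormal basis of $L^\perp$ we get \eqref{block1}. Now write $e=P_Le+d\nu$ with $d\ge c$. Then $|P_LHe|\le2X$ and $d^2H(\nu,\nu)\le H(e,e)+3X$. Hence $d^2X^2\le\tau^2+2\tau H(e,e)+6\tau X$, and \eqref{block2} follows from Young's inequality.
\end{proof}

The next lemma estimates the error in the first inequality of \eqref{garding} under a rank one change of variables. It is essential that no term of size $|\zeta|^2$ appears without the factor $\alpha$.

\begin{lemma}\label{distort}
Let $P$ be the orthogonal projection onto an $m$-dimensional subspace $E$. Set $P'=I-P$, $A=A(Y)$ and $\alpha=A:P$. Then
\begin{equation}\label{near}
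\Big|A-\frac{P'}{n-m}\Big|\le C\sqrt\alpha .
\end{equation}
If $H\in\Gamma_k$ and $G=I+\theta\otimes\zeta$, where $\theta\in E$, $|\theta|=1$ and $|\zeta|\le1$, then
\begin{equation}\label{dist}
A:G^THG\ge-C\big(|\zeta|\alpha+|P'\zeta|^3\big)\tr H.
\end{equation}
Here $C$ depends only on $n$.
\end{lemma}

\begin{proof}
We have $|PAP|\le\alpha$, $|PAP'|\le\sqrt\alpha$ and $A:P'=1-\alpha$. It remains to bound the trace free part of $A$ on $E^\perp$. Let $B=P'BP'$ be symmetric and trace free with $|B|=1$, and put $H_s=sP+B+\frac msP'$. As $s\to\infty$, we have $\sigma_j(H_s)=\binom mjs^j+O(s^{j-1})$ for $j\le m$, and
\[
\sigma_k(H_s)=m\big(n-m-\tfrac12\big)s^{m-1}+O(s^{m-2}).
\]
So $H_s\in\Gamma_k$ for $s\ge s_0(n)$, and $-A:B\le s\alpha+m/s$ by \eqref{garding}. The choice $s=s_0/\sqrt\alpha$ proves \eqref{near}.

Let $\sigma=\tr H$ and $\tau=P':H$. From \eqref{near}, \eqref{block1} and $|PAP|\le\alpha$,
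\[
\frac\tau{n-m}\le A:H+\alpha\sigma+C\sqrt{\alpha\sigma\tau},
\]
so $\tau\le C(A:H+\alpha\sigma)$. Since $A\le2\alpha P+2P'$, another use of \eqref{block1} gives
\begin{equation}\label{HA}
|HA^{1/2}|^2\le C\sigma\,(A:H+\alpha\sigma).
\end{equation}

Put $\zeta'=P'\zeta$ and consider the rotation $Q=\exp(\theta\otimes\zeta'-\zeta'\otimes\theta)$. It agrees with $G$ on $E^\perp$ up to $O(|\zeta'|^2)$. Thus $G=Q(I+T)$ with $|T|\le C|\zeta|$ and $|TP'|\le C|\zeta'|^2$, and
\[
d:=|TA^{1/2}|\le C\big(|\zeta|\sqrt\alpha+|\zeta'|^2\big).
\]
We apply \eqref{HA} to $\tilde H=Q^THQ\in\Gamma_k$ and use Young's inequality to get
\[
A:G^THG\ge A:\tilde H-2d\,|\tilde HA^{1/2}|-\sigma d^2\ge-C\sigma\big(d^2+d\sqrt\alpha\big).
\]
As $|\zeta'|^2\sqrt\alpha\le|\zeta'|\alpha+|\zeta'|^3$, this proves \eqref{dist}.
\end{proof}

Let $\cS_\Lambda(\Omega)$ be the class of $k$-convex functions in $\Omega$ with $\sigma_k(D^2u)\le\Lambda$. We need three facts from Trudinger-Wang \cite{TW1,TW2}.
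\begin{itemize}
\item Mollifications of $k$-convex functions are $k$-convex.
\item The measure $\sigma_k(D^2u)$ is weakly continuous under locally uniform convergence.
\item If $u,v$ are $k$-convex in a bounded domain and continuous on its closure, $\sigma_k(D^2u)\le\sigma_k(D^2v)$, and $u\ge v$ on the boundary, then $u\ge v$.
\end{itemize}

Let $u\in\cS_\Lambda(\Omega)$ have density $f$, and let $B\Subset\Omega$ be a ball. Let $f_j$ be the mollification of $f$ at scale $1/j$, plus the constant $1/j$. By \cite{CNS} there is a $k$-convex $v_j\in C^\infty(\bar B)$ with $\sigma_k(D^2v_j)=f_j$, equal to the mollification of $u$ on $\partial B$. Where $D^2(v_i-v_j)\ge0$, concavity gives $(\det D^2(v_i-v_j))^{1/n}\le f_i^{1/k}-f_j^{1/k}$. So the $v_j$ converge uniformly by the Alexandrov-Bakelman-Pucci estimate, and the limit is $u$ by the facts above. We call $v_j$ the {\it approximations} of $u$. Their Hessians lie in the interior of $\Gamma_k$.

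\section{Tangent Cones}

This section is preparatory. We begin with a one-sided gradient estimate.

\begin{lemma}\label{grad}
Let $u\in\cS_\Lambda(B_3)$ and $|e|=1$. If $u(x+se)-u(x)\le\eta$ for $|x|\le1$ and $0\le s\le1$, then $u_e\le16n(\eta+\Lambda^{1/k})$ in $B_{1/2}$ in the sense of distributions.
\end{lemma}

\begin{proof}
By approximation we may assume that $u$ is smooth, $0<\sigma_k(D^2u)\le\Lambda$ and $\eta>0$. Let $L=16n(\eta+\Lambda^{1/k})$ and $z\in B_{1/2}$. It suffices to show that
\[
u(x+se)-u(x)-L\big(s-\tfrac12s^2\big)-4\eta|x-z|^2\le0
\]
for $|x-z|\le\frac12$ and $0\le s\le1$. A positive maximum would be interior. At such a point put $X=D^2u(x+se)$ and $Y=D^2u(x)$. The second variations in $s$, and along $(x+\xi,s-2e\cdot\xi)$, give
\[
X(e,e)\le-L,\qquad Y\ge R_eXR_e+4L\,e\otimes e-8\eta I.
\]
By Lemma \ref{neg}, $\sigma_k$ increases along $X_t=X+t(e\otimes e-\frac1{2n}I)$ for $0\le t\le L$, so this path stays in $\Gamma_k$. Since $Y\ge R_eX_LR_e+8\Lambda^{1/k}I$, we get $\sigma_k(Y)>\Lambda$, a contradiction.
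\end{proof}

In particular, locally bounded families in $\cS_\Lambda$ are locally uniformly Lipschitz. We denote rescalings by
\[
u^{x,r}(y)=\frac{u(x+ry)-u(x)}r .
\]
If $u\in\cS_\Lambda$, then $u^{x,r}\in\cS_{\Lambda r^k}$.

\begin{coro}\label{usc}
Let $u_j\in\cS_\Lambda(\Omega)$ converge locally uniformly to $u$, and let $x_j\to x\in\Omega$. Then
\begin{equation}\label{usc1}
\limsup_{j\to\infty}h^{u_j}_{x_j}\le h^u_x .
\end{equation}
If $r_j\to0$, a subsequence of $u_j^{x_j,r_j}$ converges locally uniformly to some $U\in\cS_0(\R^n)$ with $DU\in K_u(x)$ a.e. If $u$ is differentiable at $x$, then $K_u(x)=\{Du(x)\}$.
\end{coro}

\begin{proof}
Let $|e|=1$ and $a>h^u_x(e)$. For small $r$, Lemma \ref{grad} applies to $u_j^{x,r}(y)-a\,e\cdot y$ with $\eta=\frac2r\sup_{B_{3r}(x)}|u_j-u|$. Letting $j\to\infty$ and then $r\to0$, we obtain \eqref{usc1}, which implies the second statement. For the last one, apply \eqref{usc1} to the functions $u^{x,r}$, which converge to a linear function as $r\to0$.
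\end{proof}

Support functions of uniformly bounded sets are equicontinuous, so \eqref{usc1} holds uniformly on the unit sphere.

\begin{prop}\label{cone}
If $u\in\cS_\Lambda(\Omega)$ and $x\in\Omega$, then
\[
u(x+y)=u(x)+h^u_x(y)+o(|y|),\qquad \dim K_u(x)\le k-1 .
\]
\end{prop}

\begin{proof}
Write $h=h^u_x$, and let $U$ be the limit of $u^{x,r}$ along a sequence $r\to0$. By Corollary \ref{usc}, $DU\in K_u(x)$ a.e. and $h^U_0=h$. We claim that $z\cdot DU(z)=h(z)$ whenever $U$ is differentiable at $z\ne0$. Integration along almost every ray then gives $U=h$.

Suppose the claim fails at $z$. After rotating, scaling and subtracting a linear function, we have $z=e_1$, $h(e_1)=0$ and $\partial_1U(e_1)<0$. Then $\partial_1U\le0$ a.e., and by Corollary \ref{usc} there are $\eta,\delta\in(0,1)$ with $\partial_1U\le-\eta$ a.e. in $B_{2\delta}(e_1)$. Set
\[
g=1+y_1-\frac2{\delta^2}\sum_{i\ge2}y_i^2,\qquad \cO=\{g>0,\ y_1<1\},\qquad \psi=\eta\,\frac{e^{Mg}-1}{e^{2M}-1},
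\]
with $M=5n/\delta^2$. Let $v_j$ be the approximations of $U$ in $B_3$, so that $\sigma_k(D^2v_j)=1/j$.

Assume $\partial_1v_j+\psi$ has a local maximum in $\cO$. At this point let $Y=D^2v_j$ and $A=A(Y)$. Then $Ye_1=-D\psi$, and $A:D^2\psi\le0$ because $A:D^2\partial_1v_j=0$. Let $\ell_i$ be the eigenvalues of $Y$, and $c_i$ the components of $e_1$ in an eigenbasis. By Lemma \ref{neg} and $Y_{11}=-\psi_1<0$,
\[
A(D\psi,D\psi)\ge\frac1n\sum_{\ell_i<0}\ell_i^2c_i^2\ge\frac1n\Big(\sum_{\ell_i<0}\ell_ic_i^2\Big)^2\ge\frac{\psi_1^2}n .
\]
So $A(Dg,Dg)\ge1/n$. But $A:D^2\psi$ is a positive multiple of $MA(Dg,Dg)+A:D^2g\ge\delta^{-2}$, a contradiction.

Hence $\partial_1v_j+\psi$ attains its maximum over $\bar\cO$ on $\partial\cO$, where it is at most $o(1)$ by \eqref{usc1}. It follows that $\partial_1U\le-\psi$ a.e. in $\cO$. As $0\in\cO$, this contradicts $h_0^U(e_1)=0$, and the claim is proved.

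In particular $h\in\cS_0(\R^n)$. If $\dim K_u(x)\ge k$, then after subtracting a linear function, $h\ge c|P_Ly|$ for some $c>0$ and some subspace $L$ of dimension $k$. For small $\epsilon>0$ the polynomial $|P_Ly|^2+\epsilon(c^2-|y|^2)$ is $k$-convex. It lies below $h$ on $\partial B_c$ and strictly above $h$ at $0$. This contradicts the comparison principle.
\end{proof}

\section{Doubling Inequality}

In this section $u\in\cS_\Lambda(\Omega)$, $0\in\Omega$, and $K=K_u(0)$ has dimension $m$. We subtract a linear function so that $0$ lies in the relative interior of $K$. Let $V$ be the span of $K$, and write $x=(x',x'')\in V\times V^\perp$. With $h_x=h^u_x$ and $h=h_0$, there is $c_0>0$ such that
\[
h(y)=h(y')\ge c_0|y'| .
\]
Let $v_j$ be the approximations of $u$ in a fixed ball about $0$. Constants may now depend on $u$.

\subsection*{The width of a corner}
For an $m$-dimensional subspace $E$, let $S_E$ be its unit sphere, which consists of two points if $m=1$. Define
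\[
W_0=\fint_{S_V}h,\qquad \mathcal B=\fint_{S_V}h\,\theta\otimes\theta,\qquad \mathcal J=\fint_{S_V}Dh\otimes\theta .
\]
The divergence theorem for $y_ih$ on the unit ball of $V$, and homogeneity, give
\begin{equation}\label{JB}
\mathcal J=(m+1)\mathcal B-W_0P_V .
\end{equation}
This matrix is positive definite on $V$. Indeed, for a unit vector $\xi\in V$, the number $\mathcal J(\xi,\xi)$ is a positive multiple of the integral of $(\xi\cdot y)h_\xi$ over that ball. By convexity, the integral over each chord parallel to $\xi$ is nonnegative. It is positive unless $h$ is affine on the chord, and $h$ is not affine on chords passing near $0$.

So the least eigenvalue $\beta$ of $\mathcal B$ on $V$ satisfies $(m+1)\beta>W_0$, and we can fix $\kappa>0$ with
\begin{equation}\label{kappa}
W_0-(m-1)\beta<\kappa<2\beta .
\end{equation}
Let $\mathcal M$ be the compact set of pairs $(E,\lambda)$ with $\dim E=m$, $\lambda\in E$ and $|\lambda|\le\lambda_0$, where $\lambda_0\le\frac12$ is chosen below. With $t=\tanh(\lambda\cdot\theta)$, define
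\begin{align*}
\Phi_v(x,r,E,\lambda)&=\fint_{S_E}(1+t)\,v^{x,r}\big((1-t)\theta\big)\,d\theta+\frac\kappa2|\lambda|^2,\\
F_x(E,\lambda)&=\fint_{S_E}(1-t^2)\,h_x(\theta)\,d\theta+\frac\kappa2|\lambda|^2,\qquad W(x)=\max_{\mathcal M}F_x .
\end{align*}
By Proposition \ref{cone}, $\Phi_u(x,r,\cdot)\to F_x$ as $r\to0$. By \eqref{usc1}, $W$ is upper semicontinuous.

\begin{lemma}\label{max}
If $\lambda_0$ is small, $F_0$ attains its maximum only at $(V,0)$. In particular $W(0)=W_0$.
\end{lemma}

\begin{proof}
In suitable orthonormal bases, $P_V:E\to V$ is diagonal with entries $d_i\in[0,1]$, and
\[
F_0(E,0)=\fint_{S_V}h(d_1\theta_1,\dots,d_m\theta_m)\,d\theta .
\]
The right side is convex and even in each $d_i$, hence nondecreasing for $d_i\ge0$. Its partial derivatives at $(1,\dots,1)$ are $\mathcal J_{ii}>0$. Thus $F_0(E,0)<W_0$ for $E\ne V$. For $E$ near $V$ and small $\lambda$, the inequality $\kappa<2\beta$ gives $F_0(E,\lambda)\le F_0(E,0)-c|\lambda|^2$ with $c>0$. For the remaining $E$ we have $F_0(E,\lambda)\le F_0(E,0)+\frac\kappa2\lambda_0^2<W_0$ if $\lambda_0$ is small.
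\end{proof}

\begin{lemma}\label{compact}
Let $x_j\to0$ and $r_j\to0$.
\begin{enumerate}
\item[(a)] If $\liminf\Phi_{v_j}(x_j,r_j,E_j,\lambda_j)\ge W_0$, then $(E_j,\lambda_j)\to(V,0)$ and $v_j^{x_j,r_j}\to h$. The same holds along any subsequence.
\item[(b)] If $\liminf W(x_j)\ge W_0$, then $h_{x_j}\to h$ and $u^{x_j,r_j}\to h$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases let $U$ be a subsequential limit of the rescaled functions. Since $DU\in K\subset V$, the function $U$ depends only on $y'$, and $U(y)-U(z)\le h(y-z)$. A $k$-convex function of $m<k$ variables is convex, so $U$ is convex.

(a) If $(E,\lambda)$ is a limit of $(E_j,\lambda_j)$, then $W_0\le\Phi_U(0,1,E,\lambda)\le F_0(E,\lambda)$. By Lemma \ref{max}, $(E,\lambda)=(V,0)$ and $U=h$ on $S_V$. For $\theta\in S_V$ we get $U(s\theta)\ge sh(\theta)$. This follows from $U(\theta)-U(s\theta)\le(1-s)h(\theta)$ if $0\le s\le1$, and from convexity if $s\ge1$. Hence $U=h$.

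(b) Any limit $\tilde h$ of $h_{x_j}$ is the support function of a subset of $K$, by \eqref{usc1}. As in (a), $\tilde h=h$ on $S_V$, so $\tilde h=h$. Now convexity, and \eqref{usc1} for the rescaled functions, give $U\ge h^U_0\ge h$.
\end{proof}

\subsection*{A maximum principle for the width}
The following is the main estimate of the paper. Nothing is assumed on the part of the boundary where $g<0$.

\begin{prop}\label{key}
There is $C_0>0$ such that the following holds for all small $\delta>0$. Let $\cO\Subset B_\delta$ be open, let $g$ be $C^2$ near $\bar\cO$, and let $a\in\R$. Suppose that on $\bar\cO$
\begin{equation}\label{hyp}
a-g\ge W_0-\delta,\qquad \tr_{E^\perp}D^2g\ge C_0\ \text{ whenever }\ \|P_E-P_V\|\le\tfrac12 .
\end{equation}
If $W+g<a$ on $\partial\cO\cap\{g\ge0\}$, then $W+g\le a$ in $\cO\cap\{g>0\}$.
\end{prop}

\begin{proof}
We take $\delta<\min\{1,W_0\}$ so small that the $v_j$ are uniformly Lipschitz in $B_{3\delta}$. Below, $C$ and $c_1$ are independent of $\delta,g,\eta,j$. The constants $C_g$ may depend on $g$ and $C_0$, but not on $\eta$ or $j$.

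Suppose $W+g>a$ at some point of $\cO\cap\{g>0\}$. For small $\eta>0$ set $w=\eta g^3$. Let $v=v_j$, where $j$ is large depending on $\eta$. Consider the test function
\[
Z(x,r,E,\lambda)=r\big[\Phi_v(x,r,E,\lambda)+g(x)-a\big]-\frac{r^2}{w(x)}
\]
for $x\in\bar\cO\cap\{g>0\}$, $0<r\le\delta$ and $(E,\lambda)\in\mathcal M$. With $u$ in place of $v$, it is positive somewhere by Proposition \ref{cone}. So the same is true for $v$. Where $Z>0$ we have
\begin{equation}\label{small}
W_0-\delta<\Phi_v\le C,\qquad Z\le Cr,\qquad \varepsilon:=\frac r{w}\le C,\qquad r\le C\eta g^3 .
\end{equation}
Hence $Z$ attains a positive maximum at some $(x,r,E,\lambda)$, and $r<\delta$ for small $\eta$.

We have $x\notin\partial\cO$ if $\eta$ is small and $j$ is large. Otherwise there are such maximum points with $r\to0$, $j\to\infty$ and $x\to\bar x\in\partial\cO\cap\{g\ge0\}$. By Corollary \ref{usc}, every limit of $v^{x,r}$ lies below $h_{\bar x}$. So $a\le\limsup(\Phi_v+g)\le W(\bar x)+g(\bar x)$, contrary to the assumption.

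Write $P=P_E$ and $P'=I-P$. By \eqref{small} and Lemma \ref{compact}(a), $|\lambda|$ and $\|P-P_V\|$ are as small as we wish when $\delta$ is small and $j$ is large. So the maximum is interior in all variables, and \eqref{hyp} applies to $E$. Put
\[
z=r(1-t)\theta,\quad y=x+z,\quad H=D^2v(y),\quad Y=D^2v(x),\quad A=A(Y),\quad \alpha=A:P .
\]
All averages below are over $\theta\in S_E$. Since $t$ is odd in $\theta$,
\[
r\Phi_v=\fint(1+t)v(y)-v(x)+\frac\kappa2r|\lambda|^2 .
\]
We use three variations of the maximum point.

\medskip
\noindent{\it Step 1: rotations.}
Replacing $(E,\lambda)$ by $(QE,Q\lambda)$ for a rotation $Q$ only changes $v(x+z)$ to $v(x+Qz)$. The first variation shows that $\fint(1-t^2)Dv(y)\otimes\theta$ is symmetric. Therefore
\begin{equation}\label{torque}
\fint(1-t^2)\,P'Dv(y)\otimes\theta=0 .
\end{equation}
Summing the second variations over rotations in all coordinate planes, we get
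\[
\fint(1+t)\big[|z|^2\tr H-H(z,z)-(n-1)Dv(y)\cdot z\big]\le0 .
\]
Also $r^2Z_{rr}=\fint(1+t)H(z,z)-2\varepsilon r\le0$. We add these inequalities and use $|t|\le\frac12$ and $\tr H\ge0$ to obtain
\begin{equation}\label{trace}
\fint\tr H\le\frac Cr .
\end{equation}

\medskip
\noindent{\it Step 2: reflections.}
Consider $\xi\mapsto Z(x+\xi,r,E,\lambda+2P\xi/r)$. The derivatives of $t$ and $y$ in $\xi$ at $0$ are
\begin{gather*}
Dt=\frac2r(1-t^2)\theta,\qquad D^2t=-\frac8{r^2}\,t(1-t^2)\,\theta\otimes\theta,\\
Dy=G_1:=I-2(1-t^2)\theta\otimes\theta=R_\theta(I-2t^2\theta\otimes\theta).
\end{gather*}
Note that $\fint D^2t=0$. The Hessian of $Z$ in $\xi$ is nonpositive, which means
\begin{equation}\label{var1}
Y\ge\fint(1+t)G_1^THG_1+\frac Nr+b\,D^2g-\frac{12r\varepsilon}{g^2}Dg\otimes Dg .
\end{equation}
Here $b=r(1+3\varepsilon/g)$ and
\begin{align*}
N={}&4\kappa P+4\fint(1-t^2)\,\theta\odot G_1Dv(y)\\
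&-8\fint t(1-t^2)\Big[\frac{v(y)-v(x)}r-(1+t)\,\theta\cdot Dv(y)\Big]\theta\otimes\theta .
\end{align*}
Since $P'G_1=P'$, the identity \eqref{torque} shows that $N=PNP$. This is the reason for the choice $t=\tanh(\lambda\cdot\theta)$.

Along any sequence as in Lemma \ref{compact}(a), we have $t\to0$. We identify $S_{E_j}$ with $S_V$ by rotations tending to $I$. Then $Dv(y)\to Dh(\theta)$ boundedly for a.e. $\theta\in S_V$, by Corollary \ref{usc}. So $N$ tends to
\[
4(\kappa P_V+\mathcal J-2\mathcal B)=4\big((m-1)\mathcal B+(\kappa-W_0)P_V\big),
\]
where we used \eqref{JB}. This is positive definite on $V$ by \eqref{kappa}. Hence there is $c_1>0$ such that $N\ge2c_1P$ whenever $\delta$ is small and $j$ is large.

We apply \eqref{dist} to $R_\theta HR_\theta$ with $\zeta=-2t^2\theta\in E$. Together with \eqref{trace}, it gives
\[
\fint(1+t)A:G_1^THG_1\ge-C|\lambda|^2\frac\alpha r\ge-c_1\frac\alpha r
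\]
for small $\delta$. This is the last restriction on $\delta$. Contracting \eqref{var1} with $A$, we find
\begin{equation}\label{ineq1}
A:Y\ge c_1\frac\alpha r+b\,A:D^2g-\frac{12r\varepsilon}{g^2}A(Dg,Dg).
\end{equation}

\medskip
\noindent{\it Step 3: dilations.}
Let $q=\varepsilon Dw=3rDg/g$, and consider $\xi\mapsto Z(x+\xi,r+q\cdot\xi,E,\lambda)$. Now $y$ is affine in $\xi$, with $Dy=G_2:=I+(1-t)\theta\otimes q$. The Hessian of $-(r+q\cdot\xi)^2/w(x+\xi)$ at $0$ is $\varepsilon^2D^2w$. So
\[
Y\ge\fint(1+t)G_2^THG_2+2q\odot Dg+b\,D^2g+\frac{6r\varepsilon}{g^2}Dg\otimes Dg .
\]
The matrix $q\odot Dg$ is nonnegative. By \eqref{small},
\begin{equation}\label{qb}
|q|\le C_g\eta,\qquad \frac{|q|^3}r\le C_g\eta\,r,\qquad r\le b\le C_g\eta .
\end{equation}
Thus \eqref{dist} and \eqref{trace} yield
\begin{equation}\label{ineq2}
A:Y\ge-C_g\eta\Big(\frac\alpha r+r\Big)+b\,A:D^2g+\frac{6r\varepsilon}{g^2}A(Dg,Dg).
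\end{equation}

\medskip
We add twice \eqref{ineq2} to \eqref{ineq1}, and the terms with $A(Dg,Dg)$ cancel. By \eqref{near} and \eqref{hyp},
\[
A:D^2g\ge\frac{C_0}n-C_g\sqrt\alpha\ge\frac{C_0}{2n}-C_g\alpha .
\]
Using \eqref{qb} and $r\le1$, we conclude for small $\eta$ that
\begin{equation}\label{lower}
3A:Y\ge\frac{c_1\alpha}{2r}+\frac{C_0}n\,r .
\end{equation}
On the other hand, $\sigma_k\big(sP+(\Lambda+1)s^{-m}I\big)\ge\Lambda+1\ge\sigma_k(Y)$ for every $s>0$. With $s=c_1/(6r)$, the second inequality of \eqref{garding} gives
\[
3A:Y\le\frac{c_1\alpha}{2r}+3(\Lambda+1)\Big(\frac{6r}{c_1}\Big)^m .
\]
This contradicts \eqref{lower} if $C_0=4n(\Lambda+1)(6/c_1)^m$.
\end{proof}

\subsection*{The set of wide corners}
Let
\[
\Sigma_\delta=\{x\in B_\delta:\ W(x)\ge W_0-\delta\}.
\]
By Lemma \ref{compact}(b), for each $\epsilon>0$ and all small $\delta$,
\begin{equation}\label{conic}
|u(x+y)-u(x)-h(y)|\le\epsilon|y|\qquad\text{for }x\in\Sigma_\delta,\ |y|\le2\delta .
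\end{equation}
If both $x$ and $x+y$ lie in $\Sigma_\delta$, we can use \eqref{conic} at each of them and add. This gives
\begin{equation}\label{slope}
c_0|y'|\le\epsilon|y| .
\end{equation}
Fix $\delta$ so that Proposition \ref{key} holds and \eqref{conic} holds with $\epsilon=c_0/3$. Then $|y'|\le|y''|/2$ in \eqref{slope}. Thus $\Sigma_\delta$ is the graph of a $\frac12$-Lipschitz map $\gamma$ from a subset of $V^\perp$ to $V$, with $\gamma(0)=0$. We show that this graph has no holes near $0$.

\begin{coro}\label{graph}
The map $\gamma$ is defined near $0$. Moreover, $\gamma(z)=o(|z|)$ and
\[
W(\gamma(z),z)\ge W_0-C_1|z|^2 .
\]
\end{coro}

\begin{proof}
Let $z\in V^\perp$ and $|z|,\rho\le\delta/10$. Define
\[
M(\rho)=\max\Big\{W_0-\delta,\ \max_{|x'|\le\delta/2,\ |x''-z|\le\rho}W(x)\Big\}.
\]
We claim the doubling inequality
\begin{equation}\label{doubling}
M(2\rho)\le M(\rho)+C_1\rho^2,\qquad C_1=C_0e^{16n}.
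\end{equation}
To prove it, take
\[
\cO=\{|x'|<\tfrac\delta2,\ \rho<|x''-z|<4\rho\},\qquad g=C_1\rho^2\big(e^{-n|x''-z|^2/\rho^2}-e^{-9n}\big).
\]
If $\|P_E-P_V\|\le\frac12$, then $|P_{E^\perp}\xi|^2\ge\frac34|\xi|^2$ for $\xi\in V^\perp$. So on $\bar\cO$,
\[
\tr_{E^\perp}D^2g\ge C_1e^{-16n}(3n^2-2n^2)\ge C_0 .
\]
Let $a=M(\rho)+C_1\rho^2$, so that $a-g>M(\rho)\ge W_0-\delta$. On the outer part of $\partial\cO$ we have $g<0$. On the rest of $\partial\cO$ we have $W\le M(\rho)$, because the part where $|x'|=\delta/2$ does not meet $\Sigma_\delta$. Proposition \ref{key} now gives $W\le a$ in $\cO\cap\{|x''-z|<3\rho\}$, and \eqref{doubling} follows.

We sum \eqref{doubling} over $\rho=2^{-i}|z|$, $i\ge1$, and use the upper semicontinuity of $W$. The result is
\[
W_0\le M(|z|)\le M(0)+C_1|z|^2 .
\]
If $C_1|z|^2<\delta$, there is thus a point of $\Sigma_\delta$ over $z$ at which $W\ge W_0-C_1|z|^2$. As $z\to0$, this point lies in $\Sigma_{\delta'}$ for arbitrarily small $\delta'$. So $\gamma(z)=o(|z|)$ by \eqref{slope}.
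\end{proof}

\section{Flatness of Edges}

We use the regularity theorem of Savin \cite{S} for viscosity solutions of the minimal surface system. Let $\Sigma$ be the graph of a continuous map $\gamma:B_1\subset\R^{n-m}\to\R^m$. Suppose there is no $C^2$ function $\psi$ such that $\psi|_\Sigma$ has a local maximum at a point where $\tr_LD^2\psi>0$ for all $(n-m)$-planes $L$ orthogonal to $D\psi$. If $\sup|\gamma|\le\epsilon_0(n)$, then $\Sigma$ is a smooth minimal submanifold over $B_{1/2}$. On replacing $\psi$ by $e^{M\psi}$ with $M$ large, one sees that it suffices to exclude those $\psi$ with $\tr_LD^2\psi>0$ for all $(n-m)$-planes $L$.

\medskip

\noindent{\it Proof of Theorem \ref{thm2}.}
We take $x_0=0$ and keep the notation of section 4. Let $\Sigma$ be the graph of $\gamma$ over an open ball about $0$, so small that $W\ge W_0-\delta/4$ on $\Sigma$.

\medskip
\noindent{\it Step 1: $\Sigma$ is smooth and minimal near $0$.}
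Suppose $\psi|_\Sigma$ has a local maximum at $\bar x$, and $\tr_LD^2\psi(\bar x)>0$ for all $(n-m)$-planes $L$. Set
\[
g=M\big(\psi-\psi(\bar x)-\epsilon|x-\bar x|^2\big)+\epsilon' .
\]
We choose in turn $\epsilon>0$ small, $M$ large, a small ball $\cO$ about $\bar x$, and $\epsilon'>0$ small. Then $\tr_LD^2g\ge C_0$ for all $L$ and $|g|\le\delta/4$ on $\bar\cO$, while $g<0$ on $\Sigma_\delta\cap\partial\cO$. So Proposition \ref{key} applies with $a=W_0-\delta/2$. Since $g(\bar x)>0$, it gives $W(\bar x)\le W_0-\delta/2$, a contradiction.

As $\gamma(z)=o(|z|)$, Savin's theorem applies after rescaling. We shrink $\Sigma$ so that it is smooth and minimal. Then $\Delta_\Sigma\varphi=\tr_{T\Sigma}D^2\varphi$ for every smooth function $\varphi$ on $\R^n$.

\medskip
\noindent{\it Step 2: $u$ is superharmonic on $\Sigma$.}
Otherwise a smooth function $\varphi$ on $\Sigma$ touches $u|_\Sigma$ from below at a point $\bar x$ where $\Delta_\Sigma\varphi>0$. Extend $\varphi$ to be independent of $x'$, and let $d$ be the distance to $\Sigma$. By \eqref{conic}, near $\bar x$ we have
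\[
u(x)\ge u(\gamma(x''),x'')+\tfrac23c_0|x'-\gamma(x'')|\ge\varphi(x)+\tfrac23c_0\,d(x).
\]
So for every $M>0$ the function $\psi=\varphi+\frac M2d^2$ touches $u$ from below at $\bar x$. As $M\to\infty$, we have at $\bar x$ that $\sigma_j(D^2\psi)>0$ for $j\le m$, and
\[
\sigma_k(D^2\psi)=M^m\Delta_\Sigma\varphi+O(M^{m-1})\to\infty .
\]
For large $M$ and small $\epsilon$, the function $\psi-\epsilon|x-\bar x|^2$ is $k$-convex near $\bar x$ with $\sigma_k>\Lambda$, and it touches $u$ strictly from below. This contradicts the comparison principle.

\medskip
\noindent{\it Step 3: $K_u(x)=K$ for a.e. $x\in\Sigma$.}
Fix a unit vector $e$ with $|e''|<|e'|$. It is uniformly transversal to $\Sigma$. Take $0\le\chi\in C_c^\infty(1,2)$ with $\int\chi=1$, and $0\le\phi\in C_c^\infty(\Sigma)$. For a mollification $v$ of $u$ and small $\rho>0$, define on $\Sigma$
\[
a_\rho[v](x)=-\frac1\rho\int v(x+\rho se)\chi'(s)\,ds=\int v_e(x+\rho se)\chi(s)\,ds .
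\]
We apply \eqref{block2} to $H=D^2v(x+\rho se)$ and $L=T_x\Sigma$. Here $\tau=\Delta_\Sigma[v(\cdot+\rho se)]$ by Step 1. The Cauchy-Schwarz inequality and integration by parts give
\begin{equation}\label{BV}
\Big(\int_\Sigma\phi\,\big|\nabla^\Sigma a_\rho[v]\big|\Big)^2\le CI_1(I_2+CI_1),
\end{equation}
where both factors on the right are nonnegative, and
\[
I_1=\int_\Sigma\int v(x+\rho se)\,\chi\,\Delta_\Sigma\phi\,ds,\qquad I_2=\frac1{\rho^2}\int_\Sigma\int v(x+\rho se)\,\chi''\,\phi\,ds .
\]
By lower semicontinuity, \eqref{BV} also holds for $v=u$. In that case $I_1\le C\rho$, by Step 2 and the Lipschitz bound. Further, $u(x+\rho se)=u(x)+\rho s\,h_x(e)+o(\rho)$ at every $x$, and $\int\chi''=\int s\chi''=0$. By dominated convergence,
\[
\rho I_2\to0\qquad\text{and}\qquad a_\rho[u]\to h_x(e)\ \text{ in }L^1(\Sigma)
\]
as $\rho\to0$. So the right side of \eqref{BV} tends to zero, and $h_x(e)$ is a.e. constant on $\Sigma$. By Corollary \ref{graph} and Lemma \ref{compact}(b), $h_x\to h$ as $x\to0$ in $\Sigma$. Hence the constant is $h(e)$.

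Using a countable dense set of vectors $e$, we see that for a.e. $x\in\Sigma$, $h_x=h$ on the cone $\{|y''|<|y'|\}$. For such $x$ and $y'\ne0$, the convex function $s\mapsto h_x(y'+sy'')$ is constant near $s=0$. Thus $h_x\ge h$ everywhere, that is, $K_u(x)\supset K$. Since $\dim K_u(x)\le m$, it follows that $K_u(x)\subset V$. As $h_x=h$ on $V$, we get $K_u(x)=K$.

\medskip
\noindent{\it Step 4: conclusion.}
At a.e. $x\in\Sigma$, the Lipschitz function $u|_\Sigma$ is differentiable and $h_x=h$. By Proposition \ref{cone}, $h$ is then linear on $T_x\Sigma$. Since $h\ge c_0|y'|$, this forces $T_x\Sigma=V^\perp$. Hence $\gamma=0$ near $0$. So in a neighborhood of $x_0$ in $\Pi$ we have $K_u(x)=K_u(x_0)$ almost everywhere, and $K_u(x)\supset K_u(x_0)$ everywhere by \eqref{usc1}.

Let $\mathcal G=\{x\in\Pi\cap\Omega:\ K_u(x)\supset K\}$. It is closed in $\Pi\cap\Omega$ by \eqref{usc1}. For $x\in\mathcal G$, the set $K_u(x)$ has the same affine hull as $K$, so the local statement just proved applies at $x$ with the same plane $\Pi$. It shows that $\mathcal G$ is open in $\Pi$. It also shows that $K_u$ is locally constant on $\mathcal G$, because each value $K_u(x)$ is taken almost everywhere near $x$. Therefore $K_u(x)=K$ on the component of $\Pi\cap\Omega$ containing $x_0$. There $u|_\Pi$ is differentiable with constant differential by Proposition \ref{cone}, so it is affine. \qed

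\medskip

\noindent{\it Proof of Theorem \ref{thm1}.}
By Proposition \ref{cone}, each $K_u(x)$ is a point or a segment, and $u$ is differentiable at $x$ exactly in the first case. If $K_u(x_0)=[p_-,p_+]$ with $p_-\ne p_+$, the assertion follows from Theorem \ref{thm2} and Proposition \ref{cone}. If every $K_u(x)$ is a point, then $Du$ is continuous by \eqref{usc1}. \qed

\medskip

\noindent{\it Proof of Theorem \ref{thm3}.}
If $u\notin C^1(\Omega)$, then $u$ is affine on a component $\mathcal G$ of a hyperplane section $\Pi\cap\Omega$. The relative boundary of $\mathcal G$ lies in $\partial\Omega$. In case (ii) it equals $\Pi\cap\partial\Omega$, which is excluded. In case (i) we get $u=0$ on $\mathcal G$. Since $u$ is subharmonic, the strong maximum principle gives $u\equiv0$, a contradiction.

If $\Omega=B_1$ in case (i), then $\frac12\sqrt\Lambda\,(|x|^2-1)\le u\le0$ by comparison. By this bound and Lemma \ref{grad}, these functions form a compact subset of $C(\bar B_1)$. All of them are $C^1$ in $B_1$, so by \eqref{usc1} uniform convergence in this set implies uniform convergence of the gradients on $\bar B_{1/2}$. The gradients thus form a compact subset of $C(\bar B_{1/2})$, and they are equicontinuous. \qed

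\begin{thebibliography}{TW2}

\bibitem[A]{A} A. D. Alexandrov, {\it Smoothness of the convex surface of bounded Gaussian curvature}, C. R. (Doklady) Acad. Sci. URSS 36 (1942), 195--199.

\bibitem[B]{B} S. Brendle, {\it A sharp bound for the inscribed radius under mean curvature flow}, Invent. Math. 202 (2015), 217--237.

\bibitem[C]{C} L. Caffarelli, {\it A note on the degeneracy of convex solutions to Monge Amp\`ere equation}, Comm. Partial Differential Equations 18 (1993), 1213--1217.

\bibitem[CNS]{CNS} L. Caffarelli, L. Nirenberg and J. Spruck, {\it The Dirichlet problem for nonlinear second order elliptic equations, III}, Acta Math. 155 (1985), 261--301.

\bibitem[CW]{CW} K.-S. Chou and X.-J. Wang, {\it A variational theory of the Hessian equation}, Comm. Pure Appl. Math. 54 (2001), 1029--1064.

\bibitem[D]{D} J.-P. Demailly, {\it Regularization of closed positive currents of type $(1,1)$ by the flow of a Chern connection}, Aspects Math. E26, Vieweg, 1994, 105--126.

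\bibitem[FL]{FL} A. Figalli and G. Loeper, {\it $C^1$ regularity of solutions of the Monge-Amp\`ere equation for optimal transport in dimension two}, Calc. Var. Partial Differential Equations 35 (2009), 537--550.

\bibitem[GQ]{GQ} P. Guan and G. Qiu, {\it Interior $C^2$ regularity of convex solutions to prescribing scalar curvature equations}, Duke Math. J. 168 (2019), 1641--1663.

\bibitem[He]{He} R. He, {\it Gradient estimates for Hessian equations with measure data}, arXiv:2610.38846.

\bibitem[H]{H} E. Heinz, {\it On elliptic Monge-Amp\`ere equations and Weyl's embedding problem}, J. Analyse Math. 7 (1959), 1--52.

\bibitem[IL]{IL} H. Ishii and P.-L. Lions, {\it Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990), 26--78.

\bibitem[LW]{LW} Z. Li and K. Wu, {\it Interior Hessian estimates for the quadratic Hessian equation}, arXiv:2608.23233.

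\bibitem[LMZ]{LMZ} H. Liu, S. Ma and S. Zang, {\it Gradient potential estimates for $k$-Hessian equations}, arXiv:2611.08184.

\bibitem[L]{L} Y. Lyu, {\it $C^{1,\alpha}$ and $W^{2,1+\varepsilon}$ regularity for the $2$-Hessian equation}, arXiv:2610.35839.

\bibitem[Q]{Q} G. Qiu, {\it Interior Hessian estimates for $\sigma_2$ equations in dimension three}, Front. Math. 19 (2024), 577--598.

\bibitem[S]{S} O. Savin, {\it Viscosity solutions and the minimal surface system}, Nonlinear Analysis in Geometry and Applied Mathematics, Part 2, International Press, 2018; arXiv:1705.07948.

\bibitem[SY]{SY} R. Shankar and Y. Yuan, {\it Hessian estimates for the sigma-2 equation in dimension four}, Ann. of Math. 201 (2025), 489--513.

\bibitem[T]{T} N. S. Trudinger, {\it Weak solutions of Hessian equations}, Comm. Partial Differential Equations 22 (1997), 1251--1261.

\bibitem[TW1]{TW1} N. S. Trudinger and X.-J. Wang, {\it Hessian measures I}, Topol. Methods Nonlinear Anal. 10 (1997), 225--239.

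\bibitem[TW2]{TW2} N. S. Trudinger and X.-J. Wang, {\it Hessian measures II}, Ann. of Math. 150 (1999), 579--604.

\bibitem[U]{U} J. Urbas, {\it On the existence of nonclassical solutions for two classes of fully nonlinear elliptic equations}, Indiana Univ. Math. J. 39 (1990), 355--382.

\bibitem[WY]{WY} M. Warren and Y. Yuan, {\it Hessian estimates for the sigma-2 equation in dimension 3}, Comm. Pure Appl. Math. 62 (2009), 305--321.

\end{thebibliography}

\end{document}
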